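\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Self-affine sets of positive volume]{Absolutely continuous self-affine measures and the boundary of a self-affine set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in all dimensions and for arbitrary overlaps, that an absolutely continuous self-affine measure is equivalent to the Lebesgue measure on its support, and that a self-affine set with an interior point has a boundary of volume zero.
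\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a self-affine set and let $\mu$ be a self-affine measure on $K$. That is, we are given maps $T_i(x)=A_ix+t_i$, $1\le i\le l$, with $A_i$ invertible and $\|A_i\|<1$, and weights $p_i>0$ of sum one, and $K$ and $\mu$ are the unique nonempty compact set and Borel probability measure with
\begin{equation}\label{selfaffine}
K=\bigcup_{i=1}^lT_i(K)\qquad\text{and}\qquad \mu=\sum_{i=1}^lp_i\,\mu\circ T_i^{-1};
\end{equation}
see \cite{Hut}. The support of $\mu$ is $K$, and $\mu$ is either singular or absolutely continuous. Absolute continuity of $\mu$ and the existence of interior points of $K$ are both typical for suitable linear parts and weights, see \cite{JPS} and \cite{FF}.

Suppose that $\mu$ is absolutely continuous. Is its density then positive almost everywhere in $K$? Mauldin and Simon \cite{MS} proved this for Bernoulli convolutions, and Peres, Schlag and Solomyak \cite{PSS} for all self-similar measures. The proof rests on the Lebesgue density theorem, which applies because the compositions $T_{i_1}\circ\dots\circ T_{i_m}$ map balls to balls. In the affine case the images are ellipsoids of arbitrary orientation whose eccentricity may grow exponentially in $m$. For $n\ge2$ the density theorem fails for ellipsoids, as is seen from the sets of Nikodym \cite{Nik}. Shmerkin \cite{Shm} took up the question for self-affine measures and answered it under an additional differentiation hypothesis, which holds for the systems with a common diagonal linear part studied there. See also \cite{BF} for related results. The same difficulty appears when one asks whether $|\partial K|=0$ as soon as $K$ has an interior point. This follows from the density theorem for self-similar sets, and it is known for self-affine tiles \cite{LW}, whose pieces overlap only in null sets.

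Our main result answers both questions without additional hypotheses.

\begin{theorem}\label{main}
Let $K\subset \R^n$ and $\mu$ be as in \eqref{selfaffine}.
\begin{enumerate}
\item[(a)] The measure $\mu$ is either singular with respect to the Lebesgue measure or equivalent to the restriction of the Lebesgue measure to $K$.
\item[(b)] If $K$ has an interior point, then $|\partial K|=0$.
\item[(c)] More generally, if $V\subset\R^n$ is measurable, $|V|>0$ and $|T_i(V)\setminus V|=0$ for every $i$, then $|K\setminus V|=0$.
\end{enumerate}
\end{theorem}

For $n=1$ the maps are similarities and there is nothing new, so we assume from now on that $n\ge2$. We impose no separation condition, and the matrices need not commute, nor be irreducible or dominated. In (b) the interior point cannot be replaced by the assumption $|K|>0$, since there are nowhere dense self-similar sets of positive area \cite{CJPPS}.

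Theorem \ref{main} follows from a substitute for the density theorem. By an ellipsoid we mean the image of the closed unit ball under an invertible linear map. A \emph{chain} is a finite or infinite sequence of ellipsoids with $2E_{m+1}\subset E_m$ for all $m$. An infinite chain is \emph{tame} if there is $\kappa>0$ with $B(0,\kappa^m)\subset E_m$ for all $m\ge1$.

\begin{theorem}\label{diff}
Let $f\in L^n_{\rm loc}(\R^n)$. Then almost every $x\in\R^n$ has the property that
\begin{equation}\label{cesaro}
\lim_{N\to\infty}\frac1N\sum_{m=1}^N\fint_{x+E_m}|f(y)-f(x)|\,dy=0
\end{equation}
for every tame chain $(E_m)$.
\end{theorem}

The exceptional set does not depend on the chain, and so the chain may vary with $x$ in an arbitrary way. The exponent $n$ cannot be lowered, see Remark \ref{sharp}.

We end the introduction with an outline of the argument and of its sources. The main step is Lemma \ref{maximal}. It bounds the sum of the averages of $|f|$ over a whole chain, between the scales $\delta$ and $1$, by $\log(1/\delta)$ times the $L^n$-norm of $f$. For a tame chain this is a bounded cost per ellipsoid. A single term of the sum already dominates the Nikodym maximal function, and an estimate term by term would lose too much, even with C\'ordoba's sharp planar bound \cite{Cor}. To treat all terms at once, we solve a quaternionic Monge--Amp\`ere equation whose solution has a logarithmic singularity of strength $f(x)$ at each $x\in\R^n$. The maximum of the solution over the quaternionic extension of $x+E_m$ then decreases along the chain at a rate given by the averages of $f$, whereas the total decrease is on average at most of order $\log(1/\delta)$.

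The idea of applying the quaternionic Hessian and its determinant to problems of Kakeya type is not ours. It comes from OpenAI's proof of the local smoothing conjecture \cite{OAI}, which also implies the Kakeya and Nikodym maximal conjectures; see the exposition \cite{Wan}. We claim no novelty for this idea or for the one-term case of Lemma \ref{maximal}, and some of our auxiliary steps may have counterparts in those works. No statement from them is used below. The creation of singularities by concentrating the Monge--Amp\`ere mass goes back to Demailly \cite{Dem} in the complex setting. The only deep result that we quote is an existence theorem of Alesker \cite{Ale13}.

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants that depend only on $n$, unless other parameters are displayed. We write $B$ for the closed unit ball of $\R^n$, $Q=[0,1]^n$, and $\fint$ for an integral average. A function is \emph{periodic} if it has period one in each real coordinate. For periodic $f$ on $\R^n$ we set $\|f\|_n=\|f\|_{L^n(Q)}$.

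\begin{definition}
Let $0<\delta\le1/2$. A \emph{$\delta$-chain} is a chain $E_1,\dots,E_N$ with $\delta B\subset E_m\subset B$ for all $m$. For $f\in L^1_{\rm loc}(\R^n)$ we define
\[
S_\delta f(x)=\sup\sum_{m=1}^N\fint_{x+E_m}|f|,
\]
where the supremum is over all $\delta$-chains.
\end{definition}

A $\delta$-chain has at most $1+\log_2(1/\delta)$ members. The operator $S_\delta$ is sublinear and commutes with translations, and $S_\delta f$ is lower semicontinuous.

Let $\HH$ denote the quaternions, with units $\qi,\qj,\qk$. We write the points of $\HH^n=\R^{4n}$ as
\[
q=z+w\qj=(z,w),\qquad z,w\in\CC^n,
\]
and identify $x\in\R^n$ with $(x,0)$. Quaternions act on $\HH^n$ from the right and real $n\times n$ matrices from the left. The closed unit ball of $\HH^n$ is $\BB$. Real quadratic forms on $\HH^n$ are identified with symmetric $4n\times4n$ matrices. Thus $I(h)=|h|^2$, and $D^2u(h)$ is the second derivative of $u$ in the direction $h$. The following notions are taken from \cite{Ale03}, up to normalization.

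\begin{definition}
The \emph{quaternionic Hessian} of a smooth real function $u$ on $\HH^n$ is the quadratic form
\[
\Hess u(h)=\tfrac14\big(D^2u(h)+D^2u(h\qi)+D^2u(h\qj)+D^2u(h\qk)\big).
\]
We say that $u$ is \emph{$\HH$-plurisubharmonic} if $\Hess u\ge0$ everywhere. For a positive definite form $P$ we set $\Det P=(\det P)^{1/4}$, where $\det$ is the real determinant of order $4n$.
\end{definition}

For $P=I+\Hess u>0$, this is the Moore determinant of the corresponding hyperhermitian matrix. Clearly $0<P\le P'$ implies $\Det P\le\Det P'$.

Since multiplication by $\qi$, $\qj$ or $\qk$ is an isometry, the trace of $\Hess u$ equals $\Delta u$. In particular, an $\HH$-plurisubharmonic function $u$ is subharmonic in $\R^{4n}$. It is also immediate from the definition that $\lambda\mapsto u(q_0+h\lambda)$ is subharmonic in $\HH=\R^4$ for all $q_0,h\in\HH^n$, and that $q\mapsto u(q_0+Aq)$ is $\HH$-plurisubharmonic for every real matrix $A$.

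If $h=(\alpha,\beta)$, then $h\qi=(\qi\alpha,-\qi\beta)$, $h\qj=(-\beta,\alpha)$ and $h\qk=(\qi\beta,\qi\alpha)$. Hence a function $U$ that depends only on $w$ satisfies
\begin{equation}\label{levi}
\Hess U(\alpha,\beta)=\mathcal L_U(\alpha)+\mathcal L_U(\beta),\qquad
\mathcal L_U(\xi)=\sum_{i,j=1}^n\frac{\partial^2U}{\partial w_i\partial\overline w_j}\,\xi_i\overline\xi_j .
\end{equation}

We need the following theorem of Alesker \cite{Ale13}; see also \cite{DS} for a more general result.

\begin{theorem}\label{alesker}
Let $F$ be a smooth positive periodic function on $\HH^n$ with $\int_{[0,1]^{4n}}F=1$. Then there is a smooth periodic function $\varphi$ such that
\[
I+\Hess\varphi>0\qquad\text{and}\qquad \Det(I+\Hess\varphi)=F.
\]
\end{theorem}

This is the case of the torus $\HH^n/\mathbb Z^{4n}$ in the main theorem of \cite{Ale13}. That theorem solves $(\Omega+\partial\partial_J\varphi)^n=aF\,\Omega^n$, for a suitable constant $a>0$, on compact manifolds with a flat hyperk\"ahler metric. For the standard form $\Omega$ on the torus, the left-hand side is $\Omega^n$ times the Moore determinant of $I+\Hess\varphi$, after $\varphi$ is multiplied by a fixed constant \cite{AV}. Stokes' theorem gives $a=1$. Finally, $I+\Hess\varphi$ is positive definite at a minimum point of $\varphi$, and therefore everywhere, since it never degenerates.

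\section{Auxiliary Lemmas}

We first construct functions with prescribed singularities. What matters is that the constant in \eqref{L1} and \eqref{sphere} does not depend on $f$, and that the constant in \eqref{well} does not depend on $\eps$.

\begin{lemma}\label{potential}
There is $c_0=c_0(n)>0$ with the following property. Let $f\ge0$ be smooth and periodic on $\R^n$ with $\|f\|_n\le c_0$. Then, for every $0<\eps<1/4$, there is a smooth periodic function $\varphi\le0$ on $\HH^n$ such that $I+\Hess\varphi\ge0$ and
\begin{gather}
\varphi(z,w)\le f(\re z)\log\eps+C(f)\quad\text{when }|w|\le\eps,\label{well}\\
\int_{[0,1]^{4n}}|\varphi|\le C,\label{L1}\\
\int_Q\fint_{|w|=\delta}|\varphi(x,w)|\,d\sigma(w)\,dx\le C\log\frac1\delta\quad\text{when }0<\delta\le\frac12 .\label{sphere}
\end{gather}
Here $\sigma$ is the surface measure.
\end{lemma}

\begin{proof}
We regard $f=f(\re z)$ as a function on $\HH^n$, and set
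\[
s=(|w|^2+\eps^2)^{1/2},\qquad \psi=f\log s.
\]
The form $\mathcal L_{\log s}$ has the eigenvalue $\eps^2/(2s^4)$ once and the eigenvalue $1/(2s^2)$ repeated $n-1$ times. By \eqref{levi}, the form $\Hess\log s$ has the same eigenvalues, with real multiplicities $4$ and $4(n-1)$.

Let $|w|\le1/2$. Then $s<1$, and both $|\log s|$ and $|\nabla\log s|$ are at most $1/s$. The product rule gives a constant $L=L(f)\ge1$ for which
\begin{equation}\label{P}
I+\Hess\psi\le P:=f\Hess\log s+\frac Ls\,I.
\end{equation}
The form $P$ is positive definite, and
\[
G:=\Det P=\Big(\frac{f\eps^2}{2s^4}+\frac Ls\Big)\Big(\frac f{2s^2}+\frac Ls\Big)^{n-1}
\le\frac{f^n\eps^2}{s^{2n+2}}+\frac{C(f)}{s^{2n-1}} .
\]
The integral $\gamma=\int_{\CC^n}\eps^2s^{-2n-2}\,dw$ is finite and independent of $\eps$. Hence, for $0<r<1/4$,
\[
\int_{[0,1]^{2n}}\int_{|w|<2r}G\,dw\,dz\le\gamma\|f\|_n^n+C(f)\,r.
\]
Define $c_0$ by $\gamma c_0^n=1/4$, and fix $r=r(f)$ so small that the right-hand side is at most $1/2$. Let $0\le\chi(w)\le1$ be a smooth function that equals one for $|w|\le r$ and is supported in $\{|w|<2r\}$. We extend $\chi G$ periodically and put
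\[
F=\chi G+1-\int_{[0,1]^{4n}}\chi G .
\]
Then $F$ is smooth and positive, has integral one, and satisfies $F>G$ for $|w|\le r$. Let $\varphi$ be given by Theorem \ref{alesker}, normalized by $\max\varphi=0$.

Being periodic in $z$, the function $\varphi-\psi$ attains a maximum on $\{|w|\le r\}$. At a maximum point with $|w|<r$ we would have $D^2\varphi\le D^2\psi$. By \eqref{P}, this would give $0<I+\Hess\varphi\le P$ and hence $F\le G$, which is false. So the maximum is attained where $|w|=r$, and we obtain
\[
\varphi\le f\log s+\|f\|_\infty\log(1/r)
\]
for $|w|\le r$. The same inequality holds for $|w|>r$, where its right-hand side is nonnegative. Since $s\le2\eps$ for $|w|\le\eps$, we arrive at \eqref{well}.

Next, choose $q_0$ with $\varphi(q_0)=0$. The function $\varphi(q)+|q-q_0|^2/2$ is $\HH$-plurisubharmonic, hence subharmonic, and therefore
\[
\fint_{q_0+\sqrt n\,\BB}|\varphi|\le\frac n2.
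\]
This ball contains a period cube, and \eqref{L1} follows.

We now replace $\varphi$ by $\int_Q\varphi(z+\qi y,w)\,dy$. This preserves \eqref{well}, \eqref{L1} and the inequalities $\varphi\le0$ and $I+\Hess\varphi\ge0$, and makes $\varphi$ independent of $\im z$. Then $U(w)=\int_Q\varphi(x,w)\,dx$ is the average of $\varphi$ over all translations in $z$, so that $I+\Hess U\ge0$. By \eqref{levi}, the function $U(w)+|w|^2$ is plurisubharmonic on $\CC^n$ in the usual sense. Its mean $m(t)$ over the sphere $|w|=t$ is thus an increasing convex function of $\log t$. We have $m(1)\le1$, and \eqref{L1} gives
\[
m(1/2)\ge\fint_{|w|<1/2}U\ge-C.
\]
For $\delta\le1/2$, convexity yields
\[
m(\delta)\ge m(1/2)-\big(m(1)-m(1/2)\big)\log_2\frac1{2\delta}\ge-C\log\frac1\delta .
\]
The left-hand side of \eqref{sphere} equals $\delta^2-m(\delta)$, and the proof is complete.
\end{proof}

The next two lemmas show that a bound like \eqref{well} lowers the function by a definite amount at unit distance. We begin with a single quaternionic line.

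\begin{lemma}\label{line}
Let $0<\eps<1/4$, $\Lambda>0$ and $D=\{(a,b)\in\CC^2:|a|^2+|b|^2\le9\}$. Let $h\ge0$ be a $\Lambda$-Lipschitz function on $\CC$ that vanishes for $|a|\ge1$. Suppose that $g$ is smooth and subharmonic in $\CC^2=\R^4$, that $g\le0$ on $D$, and that
\[
g(a,b)\le h(a)\log\eps+\Lambda\qquad\text{when }(a,b)\in D\text{ and }|b|=\eps.
\]
Then
\[
g(0,1)\le-\frac1{8\pi}\int_\CC h+\frac{8\Lambda}{\log(1/\eps)} .
\]
\end{lemma}

\begin{proof}
All integrals over $\CC$ are with respect to area. The potential
\[
p(a,b)=\frac1{2\pi}\int_\CC\frac{h(\zeta)}{|a-\zeta|^2+|b|^2}\,d\zeta
\]
is harmonic for $b\ne0$. Write $H=\frac1{8\pi}\int h$. Then $p\le H$ on $\partial D$ and $p(0,1)\ge2H$. Notice that $h\le\Lambda$. For $|a|\le3$ and $|b|=\eps$ we therefore have
\begin{align*}
p(a,b)&\le\frac1{2\pi}\int_{|\zeta|\le4}\frac{h(a)+\Lambda|\zeta|}{|\zeta|^2+\eps^2}\,d\zeta\\
&\le h(a)\log\frac5\eps+4\Lambda\le h(a)\log\frac1\eps+6\Lambda .
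\end{align*}
Consequently $g+p\le7\Lambda$ on $D\cap\{|b|=\eps\}$. The function
\[
g+p-H-7\Lambda\,\frac{\log(3/|b|)}{\log(3/\eps)}
\]
is thus nonpositive on the boundary of $D\cap\{|b|\ge\eps\}$, and it is subharmonic in the interior. By the maximum principle it is nonpositive at $(0,1)$. Since $7\log3<8$, the claim follows.
\end{proof}

\begin{lemma}\label{drop}
Let $0<\eps<1/4$, $\Lambda>0$, and let $f\colon\R^n\to[0,\Lambda]$ be $\Lambda$-Lipschitz. Suppose that $u$ is $\HH$-plurisubharmonic, that $u\le0$ on $8\BB$, and that
\[
u(z,w)\le f(\re z)\log\eps+\Lambda\qquad\text{when }(z,w)\in8\BB\text{ and }|w|\le\eps.
\]
Then
\[
\max_{\BB}u\le-c\fint_Bf+\frac{C\Lambda}{\log(1/\eps)} .
\]
\end{lemma}

\begin{proof}
Set
\[
W=\{(z,w):|\re z|<2,\ |\im z|<1,\ |w|<1\}\subset3\BB
\]
and fix $(z,w)\in W$. Since
\[
(z,0)+(w,0)(a+b\qj)=(z+aw,bw)\qquad\text{for }a,b\in\CC,
\]
the function $g(a,b)=u(z+aw,bw)$ is subharmonic in $\R^4$. For $(a,b)\in D$ the point $(z+aw,bw)$ lies in $6\BB$. The function
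\[
h(a)=(1-|a|)_+\,f\big(\re(z+aw)\big)
\]
is $2\Lambda$-Lipschitz and does not exceed $f(\re(z+aw))$. Moreover, $\log\eps<0$, and $|bw|\le\eps$ when $|b|=\eps$. Hence Lemma \ref{line} applies with $2\Lambda$ in place of $\Lambda$, and it gives
\begin{equation}\label{pointwise}
u(z,w)\le-\frac1{8\pi}\int_{|a|<1}(1-|a|)f\big(\re z+\re(aw)\big)\,da+\frac{16\Lambda}{\log(1/\eps)} .
\end{equation}
For $|a|<1$ and $|w|<1$ we have
\[
\int_{|x|<2}f\big(x+\re(aw)\big)\,dx\ge\int_Bf .
\]
Integration of \eqref{pointwise} over $W$ therefore yields
\begin{equation}\label{overW}
\int_Wu\le-c\fint_Bf+\frac{C\Lambda}{\log(1/\eps)} .
\end{equation}
Finally, let $q\in\BB$. Then $W\subset q+4\BB\subset8\BB$. As $u$ is subharmonic and nonpositive on $8\BB$,
\[
u(q)\le\fint_{q+4\BB}u\le\frac1{|4\BB|}\int_Wu .
\]
Together with \eqref{overW}, this proves the lemma.
\end{proof}

Real linear maps preserve $\HH$-plurisubharmonicity. Hence Lemma \ref{drop} can be used on every ellipsoid with the same constant $c$, and this leads to our main estimate.

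\begin{lemma}\label{maximal}
Let $0<\delta\le1/2$ and let $f\in L^n_{\rm loc}(\R^n)$ be periodic. Then
\begin{equation}\label{strong}
\int_QS_\delta f\le C\log(1/\delta)\,\|f\|_n
\end{equation}
and, for every $t>0$,
\begin{equation}\label{weak}
|\{x\in Q:S_\delta f(x)>t\}|\le\Big(\frac{C\log(1/\delta)\,\|f\|_n}t\Big)^n .
\end{equation}
\end{lemma}

\begin{proof}
We have the trivial pointwise bound $S_\delta f\le C(\delta)\|f\|_n$. By sublinearity and approximation, it thus suffices to prove \eqref{strong} for smooth $f\ge0$ with $\|f\|_n=c_0$. Let $0<\eps<1/4$ and take $\varphi$ from Lemma \ref{potential}. Fix $x\in\R^n$ and consider the $\HH$-plurisubharmonic function
\[
u(q)=\varphi(q)+\tfrac12|q-x|^2 .
\]

To an ellipsoid $E=A(B)$ we associate
\[
\widehat E=A(\BB)\subset\HH^n\qquad\text{and}\qquad M(E)=\max_{x+\widehat E}u .
\]
A real matrix has the same operator norm on $\R^n$ as on $\HH^n$. Therefore $\widehat E$ does not depend on the choice of $A$, and $E\subset E'$ implies $\widehat E\subset\widehat{E'}$ and $M(E)\le M(E')$.

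Suppose that $\delta B\subset E=A(B)\subset B$. By \eqref{L1},
\[
M(8E)\ge\fint_{x+\delta\BB}\varphi\ge-C\delta^{-4n}.
\]
Since $\|A\|\le1$, this and \eqref{well} show that the functions
\[
q\mapsto u(x+Aq)-M(8E)\qquad\text{and}\qquad y\mapsto f(x+Ay)
\]
satisfy the assumptions of Lemma \ref{drop}, with a constant $\Lambda=\Lambda(f,\delta)$ that is independent of $x$, $E$ and $\eps$. We conclude that
\begin{equation}\label{step}
c\fint_{x+E}f\le M(8E)-M(E)+\frac{C(f,\delta)}{\log(1/\eps)} .
\end{equation}

Now let $E_1,\dots,E_N$ be a $\delta$-chain. Then $8E_{m+3}\subset E_m$, and so $M(8E_{m+3})\le M(E_m)$. Hence the sum of $M(8E_m)-M(E_m)$ over the indices in one residue class modulo $3$ is at most $M(8B)-M(\delta B)$. Furthermore, $M(8B)\le32$ because $\varphi\le0$, and $M(\delta B)\ge\varphi(x,w)$ whenever $|w|=\delta$. We sum \eqref{step} over the chain, recall that $N\le1+\log_2(1/\delta)$, and take the supremum over all $\delta$-chains. The result is
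\[
c\,S_\delta f(x)\le96+3\fint_{|w|=\delta}|\varphi(x,w)|\,d\sigma(w)+\frac{C(f,\delta)}{\log(1/\eps)} .
\]
The function $\varphi$ is the same for all $x$. Integrating over $Q$ and using \eqref{sphere}, we get
\[
c\int_QS_\delta f\le C\log\frac1\delta+\frac{C(f,\delta)}{\log(1/\eps)} .
\]
Letting $\eps\to0$ gives \eqref{strong}.

We pass to \eqref{weak} by the standard device of random translations, as in \cite{Ste}. Regard $Y=\{S_\delta f>t\}$ as a subset of $\R^n/\mathbb Z^n$, assume that $|Y|>0$, and let $J=\lceil1/|Y|\rceil\le2/|Y|$. For independent uniformly distributed points $y_1,\dots,y_J$, the expected measure of $\bigcup_j(Y+y_j)$ is $1-(1-|Y|)^J\ge1/2$. Fix points for which this measure is at least $1/2$, and let $\widetilde f=\max_j|f(\cdot-y_j)|$. Then $S_\delta\widetilde f>t$ on the union. By \eqref{strong},
\[
\frac t2\le C\log(1/\delta)\,\|\widetilde f\|_n\le C\log(1/\delta)\Big(\frac2{|Y|}\Big)^{1/n}\|f\|_n,
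\]
which is \eqref{weak}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{diff}]
The members of an infinite chain shrink to the origin, and finitely many terms do not affect \eqref{cesaro}. Thus the statement is local, and we may assume that $f$ is real-valued and periodic. It is enough to show, for every such $f$, that at almost every $x$ all tame chains satisfy
\begin{equation}\label{reduced}
\lim_{N\to\infty}\frac1N\sum_{m=1}^N\Big|\fint_{x+E_m}f-f(x)\Big|=0 .
\end{equation}
Indeed, by applying this to $|f-r|$ for all rational $r$, we see that almost everywhere the upper limit in \eqref{cesaro} is at most $\inf_r2|f(x)-r|=0$.

After discarding finitely many terms and renumbering, every tame chain satisfies
\begin{equation}\label{size}
2^{-2^Lm}B\subset E_m\subset2^{-m}B\qquad\text{for all }m\ge1
\end{equation}
with some integer $L\ge1$. We may therefore fix $L$ and consider only the chains that satisfy \eqref{size}. Put $\delta_k=2^{-2^{k+L+1}}$. The ellipsoids $E_m$ with $2^k\le m<2^{k+1}$ then form a $\delta_k$-chain and are contained in $2^{-2^k}B$.

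Let $f_k$ be obtained by averaging $f$ over the dyadic cubes of side length $2^{-2^k}$. Then $f_k\to f$ almost everywhere, and
\begin{equation}\label{martingale}
\sum_{k=0}^\infty\|f_{k+1}-f_k\|_n^n\le C\|f\|_n^n .
\end{equation}
To see \eqref{martingale}, observe that $f\mapsto(f_{k+1}-f_k)_k$ is bounded from $L^p(Q)$ to $\ell^p(L^p(Q))$ for $p=2$ by orthogonality and trivially for $p=\infty$, and interpolate. For $k\ge1$ we write
\[
f=f_{k-1}+g_k+(f-f_{k+L+3}),\qquad g_k=f_{k+L+3}-f_{k-1},
\]
and estimate the averages of the three terms over $x+E_m$ for $2^k\le m<2^{k+1}$.

The points of $Q$ within distance $2^{-2^k}$ of the boundary of a dyadic cube of side length $2^{-2^{k-1}}$ form a set of measure at most $C2^{-2^{k-1}}$. By the Borel--Cantelli lemma, for almost every $x$ and all $k\ge k(x)$,
\begin{equation}\label{first}
\fint_{x+E_m}f_{k-1}=f_{k-1}(x).
\end{equation}

For the second term, \eqref{weak} and \eqref{martingale} give, for every $t>0$,
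\[
\sum_{k=1}^\infty|\{x\in Q:2^{-k}S_{\delta_k}g_k(x)>t\}|\le\frac{C(L)}{t^n}\sum_{k=1}^\infty\|g_k\|_n^n<\infty .
\]
Another application of the Borel--Cantelli lemma shows that
\begin{equation}\label{second}
2^{-k}S_{\delta_k}g_k(x)\to0\qquad\text{for almost every }x .
\end{equation}

The third term has integral zero over each dyadic cube of side length $\delta_k^4$. Let $k$ be so large that $\tau=\sqrt n\,\delta_k^3<1$. The cubes have diameter $\tau\delta_k$, and $(1-\tau)E_m+\tau\delta_kB\subset E_m$. Hence each cube that meets $x+(1-\tau)E_m$ is contained in $x+E_m$. The part of $x+E_m$ outside these cubes has measure at most $n\tau|E_m|$. Since $|E_m|\ge c\delta_k^n$ and $n\ge2$, H\"older's inequality gives
\begin{equation}\label{third}
\Big|\fint_{x+E_m}(f-f_{k+L+3})\Big|\le C\tau^{1-\frac1n}|E_m|^{-\frac1n}\|f\|_n\le C\delta_k^{1/2}\|f\|_n .
\end{equation}

Combining \eqref{first} and \eqref{third}, we obtain for almost every $x$ and all large $k$
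\begin{multline*}
2^{-k}\sum_{2^k\le m<2^{k+1}}\Big|\fint_{x+E_m}f-f(x)\Big|\\
\le|f_{k-1}(x)-f(x)|+2^{-k}S_{\delta_k}g_k(x)+C\delta_k^{1/2}\|f\|_n .
\end{multline*}
Neither the exceptional set nor the right-hand side depends on the chain. By \eqref{second}, the right-hand side tends to zero almost everywhere. Summation over the dyadic blocks gives \eqref{reduced}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start with (c). Choose $R>0$ with $K\subset RB$ and $|V\cap RB|>0$, and an integer $\nu\ge1$ with $\max_i\|A_i\|^\nu\le1/2$.

Let $x\in K$. By \eqref{selfaffine}, there is a sequence $i_1,i_2,\dots$ such that $x\in\Psi_m(K)$ for every $m\ge1$, where
\[
\Psi_m=T_{i_1}\circ T_{i_2}\circ\dots\circ T_{i_{m\nu}} .
\]
Define
\[
E_m=A_{i_1}A_{i_2}\cdots A_{i_{m\nu}}(2RB).
\]
The choice of $\nu$ makes $(E_m)$ a chain. It is tame, because $E_m$ contains the ball of radius $2R(\max_i\|A_i^{-1}\|)^{-m\nu}$ about the origin. Since $x\in\Psi_m(RB)$, we have $\Psi_m(RB)\subset x+E_m$. Moreover, $\Psi_m(V)\subset V$ up to a null set. Therefore
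\begin{equation}\label{lower}
\frac{|V\cap(x+E_m)|}{|E_m|}\ge\frac{|\Psi_m(V\cap RB)|}{|E_m|}=\frac{|V\cap RB|}{|2RB|}>0
\end{equation}
for all $m$. If $x\notin V$, then \eqref{lower} shows that \eqref{cesaro} fails at $x$ for the characteristic function of $V$. By Theorem \ref{diff}, we conclude that $|K\setminus V|=0$.

For (b), let $V$ be the interior of $K$. Each $T_i(V)$ is an open subset of $K$, and so $T_i(V)\subset V$. By (c), the set $\partial K=K\setminus V$ has volume zero.

It remains to prove (a). The maps $T_i$ and their inverses preserve null sets. Hence the absolutely continuous part of $\mu$ also satisfies the second equation in \eqref{selfaffine}, and by uniqueness it is a multiple of $\mu$. So, if $\mu$ is not singular, it has a density $\rho$, and
\[
\rho=\sum_{i=1}^lp_i\,|\det A_i|^{-1}\rho\circ T_i^{-1}\qquad\text{almost everywhere}.
\]
As all $p_i$ are positive, the set $V=\{\rho>0\}$ satisfies the assumptions of (c). Thus $\rho>0$ almost everywhere in $K$. Since $\mu(\R^n\setminus K)=0$, this is the asserted equivalence.
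\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{diff} is false for $L^p_{\rm loc}$ when $1\le p<n$. Let $h_k$ equal $k^22^k$ on the balls of radius $4^{-k}$ centered at the points of $2^{-k}\mathbb Z^n$, and zero elsewhere. Then $\int_Qh_k^p\le Ck^{2p}2^{-k(n-p)}$, so that $f=\sum_{k\ge1}h_k\in L^p_{\rm loc}(\R^n)$.

Fix $x$ with $f(x)<\infty$. For large $k$, let $D_k$ be an ellipsoid with one semiaxis of length $\sqrt n\,2^{-k}$, pointing from $x$ to a nearest point of $2^{-k}\mathbb Z^n$, and with the other semiaxes of length $2\cdot4^{-k}$. Then $x+D_k$ contains one of the balls above, and hence $\fint_{x+D_k}f\ge ck^2$. Let $k$ run through the large powers of $3$, and insert the balls $2^{-j}B$, $2k\le j\le5k/2$, between $D_k$ and $D_{3k}$. This produces a chain in which the index $N$ of $D_k$ is comparable to $k$, and the chain is therefore tame. For these $N$ the means in \eqref{cesaro} tend to infinity.
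\end{remark}

\begin{thebibliography}{CJPPS06}

\bibitem[Ale03]{Ale03}
S.~Alesker.
\newblock Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables.
\newblock {\em Bull. Sci. Math.}, 127:1--35, 2003.

\bibitem[Ale13]{Ale13}
S.~Alesker.
\newblock Solvability of the quaternionic Monge--Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric.
\newblock {\em Adv. Math.}, 241:192--219, 2013.

\bibitem[AV06]{AV}
S.~Alesker and M.~Verbitsky.
\newblock Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry.
\newblock {\em J. Geom. Anal.}, 16:375--399, 2006.

\bibitem[BF13]{BF}
J.~Barral and D.-J. Feng.
\newblock Multifractal formalism for almost all self-affine measures.
\newblock {\em Comm. Math. Phys.}, 318:473--504, 2013.

\bibitem[CJPPS06]{CJPPS}
M.~Cs\"ornyei, T.~Jordan, M.~Pollicott, D.~Preiss, and B.~Solomyak.
\newblock Positive-measure self-similar sets without interior.
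\newblock {\em Ergodic Theory Dynam. Systems}, 26:755--758, 2006.

\bibitem[C\'or77]{Cor}
A.~C\'ordoba.
\newblock The Kakeya maximal function and the spherical summation multipliers.
\newblock {\em Amer. J. Math.}, 99:1--22, 1977.

\bibitem[Dem93]{Dem}
J.-P. Demailly.
\newblock A numerical criterion for very ample line bundles.
\newblock {\em J. Differential Geom.}, 37:323--374, 1993.

\bibitem[DS23]{DS}
S.~Dinew and M.~Sroka.
\newblock On the Alesker--Verbitsky conjecture on hyperK\"ahler manifolds.
\newblock {\em Geom. Funct. Anal.}, 33:875--911, 2023.

\bibitem[FF22]{FF}
D.-J. Feng and Z.~Feng.
\newblock Typical self-affine sets with non-empty interior.
\newblock arXiv:2209.09126, 2022.

\bibitem[Hut81]{Hut}
J.~E. Hutchinson.
\newblock Fractals and self-similarity.
\newblock {\em Indiana Univ. Math. J.}, 30:713--747, 1981.

\bibitem[JPS07]{JPS}
T.~Jordan, M.~Pollicott, and K.~Simon.
\newblock Hausdorff dimension for randomly perturbed self affine attractors.
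\newblock {\em Comm. Math. Phys.}, 270:519--544, 2007.

\bibitem[LW96]{LW}
J.~C. Lagarias and Y.~Wang.
\newblock Self-affine tiles in $\R^n$.
\newblock {\em Adv. Math.}, 121:21--49, 1996.

\bibitem[MS98]{MS}
R.~D. Mauldin and K.~Simon.
\newblock The equivalence of some Bernoulli convolutions to Lebesgue measure.
\newblock {\em Proc. Amer. Math. Soc.}, 126:2733--2736, 1998.

\bibitem[Nik27]{Nik}
O.~Nikodym.
\newblock Sur la mesure des ensembles plans dont tous les points sont rectilin\'eairement accessibles.
\newblock {\em Fund. Math.}, 10:116--168, 1927.

\bibitem[Ope26]{OAI}
OpenAI.
\newblock Local smoothing for the Euclidean wave equation.
\newblock Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem[PSS00]{PSS}
Y.~Peres, W.~Schlag, and B.~Solomyak.
\newblock Sixty years of Bernoulli convolutions.
\newblock In {\em Fractal geometry and stochastics II}, volume~46 of {\em Progr. Probab.}, pages 39--65. Birkh\"auser, Basel, 2000.

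\bibitem[Shm06]{Shm}
P.~Shmerkin.
\newblock Overlapping self-affine sets.
\newblock {\em Indiana Univ. Math. J.}, 55:1291--1331, 2006.

\bibitem[Ste61]{Ste}
E.~M. Stein.
\newblock On limits of sequences of operators.
\newblock {\em Ann. of Math. (2)}, 74:140--170, 1961.

\bibitem[Wan26]{Wan}
X.~Wang.
\newblock OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective.
\newblock arXiv:2611.30274, 2026.

\end{thebibliography}

\end{document}
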